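\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newcommand{\pres}[3]{\textnormal{#1}\langle #2 \mid #3\rangle}
\newcommand{\dn}{{\downarrow}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollarys}{Corollary}
\newtheorem{theoremB}{Theorem}
\renewcommand{\thetheoremB}{\Alph{theoremB}}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\title[Divisibility in cancellative one-relation monoids]{On the Divisibility Problems for Cancellative One-relation Monoids}
\author{Claude}
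\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the left and right divisibility problems are decidable in every cancellative one-relation monoid. This establishes, for one defining relation, a theorem announced by Sarkisian in 1981 whose proof was later found to contain a gap. The main step is to show that every infinite obstruction to divisibility is ultimately periodic and is witnessed by a finite automaton. For this we arrange the ideals of the divisibility order into a tree, and bound its branching by the first $L^2$-Betti number of the associated one-relator group. As a corollary, we solve the word problem for a family of non-cancellative one-relation monoids.
\end{abstract}

\maketitle

\noindent Whether every monoid $\pres{Mon}{A}{u=v}$ has decidable word problem is a question which goes back to Thue \cite{Thue}. Two large classes were dealt with by Adian \cite{Adian66}, in both cases by passing to a one-relator group and applying Magnus' theorem \cite{Magnus}. The first consists of the \emph{special} monoids, for which $v$ is empty. These are governed by their groups of units. The same is true of their divisibility problems \cite{Adian66,Makanin} and, by work of Nyberg-Brodda \cite{NBspecial}, of their language theory. The second consists of the \emph{cycle-free} monoids, for which $u$ and $v$ are non-empty, begin with different letters, and end with different letters. Such a monoid embeds in $\pres{Gp}{A}{u=v}$. Here, however, the group does not settle divisibility. To decide whether $w=yz$ for some $z$, one has to decide whether $y^{-1}w$ can be written as a positive word, and the word problem for the group gives no bound on the length of such a word.

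Divisibility is central to the subject. Adian \& Oganesian \cite{AO} reduced the word problem for all one-relation monoids to the left divisibility problem for those in which $u$ and $v$ begin with different letters. For these, Adian's algorithm $\mathfrak{A}$ \cite{Adian76} finds the quotient when there is one, but it may run forever when there is none. In 1981, Sarkisian \cite{Sarkisian} announced that the divisibility problems are decidable for all cycle-free presentations, with any number of relations. Several results were built on this, notably by Oganesian \cite{Oganesian}, before a gap was found in the proof. A preprint by Malkhasyan \cite{Malkhasyan} claims the same statement, but the later survey \cite[\S4.4]{NBsurvey} records it as a hypothesis, and we make no use of either argument. Its first case is the following.

\begin{question}\label{Q:main}
Are the divisibility problems decidable for every cycle-free one-relation monoid?
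\end{question}

In this article we answer Question~\ref{Q:main} affirmatively.

\begin{theoremB}\label{Thm:A}
The left and right divisibility problems are decidable in every cancellative one-relation monoid.
\end{theoremB}

The proof explains how divisibility can fail. It suffices to treat two generators $a,b$. If $a$ does not divide $w$, then there is a canonical sequence $R_1,R_2,\dots$ of prefixes of $u$ and $v$ which records where the attempt to bring $a$ to the front of $w$ is held up. We call it the \emph{Adian sequence} of $w$, as it is modelled on the prefix decompositions used by $\mathfrak{A}$. The difficulty is to recognise that it is infinite.

\begin{theoremB}\label{Thm:B}
In a cycle-free monoid $\pres{Mon}{a,b}{u=v}$, every infinite Adian sequence is ultimately periodic.
\end{theoremB}

We show further that an infinite Adian sequence always has a finite certificate, which we call a \emph{trap}. Theorem~\ref{Thm:A} follows from this. It has the following consequence for the word problem in the non-cancellative case.

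\begin{corollarys}
Let $m\geq1$, and let $u$ and $v$ be products of the blocks $a,ba,\dots,b^ma$. Suppose that the first block of $u$ is $b^ma$, that the first block of $v$ is $a$, and that their last blocks differ. Then $\pres{Mon}{a,b}{u=v}$ has decidable word problem.
\end{corollarys}

We do not solve the word problem for all one-relation monoids, nor do we prove Sarkisian's statement for more than one relation.

The article is organised as follows. In \S\ref{Sec:tree} we give the set of ideals of the divisibility order a tree structure, on which $G=\pres{Gp}{a,b}{u=v}$ acts. A non-periodic Adian sequence would produce a branch with trivial stabiliser. For a free group the number of orbits of such branches is bounded by an Euler characteristic count, in the manner of Gaboriau \& Levitt \cite{GL}. In \S\ref{Sec:groups} we show that $G$ is assembled from free groups by unions and extensions by $\Z$. In \S\ref{Sec:count} we carry the bound through these operations, and find that for $G$ it is zero. The theorems are proved in \S\ref{Sec:div}. Theorem~\ref{Thm:B} was suggested by Fenley's theorem that non-separated leaves of an Anosov flow are periodic \cite{Fenley}.

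\section{Introduction}

\noindent The reader is expected to know the basic theory of presentations, $2$-complexes, and homology of groups. Throughout, $\chi$ denotes the Euler characteristic.

\subsection{Basic notation}

Equality of words is written $\equiv$. Until \S\ref{Sub:proof} we fix a cycle-free monoid
\[
M=\pres{Mon}{a,b}{r_a=r_b},\qquad r_a\equiv aP_a,\quad r_b\equiv bP_b,
\]
and we let $r\in M$ be the common value of $r_a$ and $r_b$. If $x$ is one of the two letters, then $\bar x$ is the other. Let $G$ be the group with the same presentation. Then $M$ embeds in $G$ \cite{Adian66}. The relator $r_ar_b^{-1}$ is cyclically reduced and is not a proper power. We use the following facts about $G$.
\begin{itemize}
\item It is torsion-free and locally indicable \cite{Brodskii}.
\item No proper non-empty subword of a cyclic conjugate of the relator is trivial in $G$ \cite{Weinbaum}.
\item Its finitely generated subgroups are finitely presented \cite{JZL}.
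\item Given $g,p\in G$, it is decidable whether $g\in\langle p\rangle$ \cite{McCool}.
\end{itemize}

Write $g\leq h$ if $g^{-1}h\in M$. This is a left-invariant partial order on $G$, which restricts to left divisibility on $M$. We put $\dn h=\{g\in G\mid g\leq h\}$. The Cayley complex $X$ has an edge $(g,x)$ from $g$ to $gx$ for each letter $x$. It also has a $2$-cell with \emph{source} $g$ and \emph{sink} $gr$, whose two \emph{sides} are labelled $r_a$ and $r_b$. Connectedness of subsets of $G$ refers to the edges of $X$. The stabiliser of an object $S$ is written $G_S$.

\subsection{Reversing}

To \emph{reverse} a word over $\{a,b\}^{\pm1}$ is to apply the rules
\[
x^{-1}x\to\varepsilon,\qquad x^{-1}\bar x\to P_xP_{\bar x}^{-1}\qquad (x\in\{a,b\}).
\]
Left-hand sides cannot overlap. Hence if one reversing sequence from a word terminates, then all do, and with the same result. The following lemma is well known; cf.\ \cite{Adian76,Dehornoy}. Its proof does not use the last letters of $r_a$ and $r_b$.

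\begin{lemma}\label{Lem:rev}
The monoid $M$ is left cancellative. Positive words $y,z$ have a common right multiple in $M$ if and only if the reversing of $y^{-1}z$ terminates. If it ends in $y'(z')^{-1}$, then $yy'=zz'$ is their least common right multiple.
\end{lemma}

\begin{proof}
Let $d(y,z)$ be the least number of applications of the relation which turn $y$ into $z$. We claim that a shortest derivation changes the first letter at most once, so that $d(xy,xz)=d(y,z)$. We argue by induction on its length. Between two consecutive changes one passes from some $r_xz_1$ to $r_xz_2$. By induction one can pass from $z_1$ to $z_2$ as quickly, and then both changes can be omitted. The claim also shows that if $ay=bz$ in $M$, then $d(y,P_at)+d(z,P_bt)<d(ay,bz)$ for some word $t$.

Suppose that $d(y\alpha,z\beta)=n<\infty$. We show by induction on $(n,|y|+|z|)$ that $y^{-1}z$ reverses to some $y'(z')^{-1}$, and that $d(\alpha,y't)+d(\beta,z't)\leq n$ for some $t$. This is immediate if $y$ or $z$ is empty, or if they have the same first letter. Otherwise, say $y\equiv ay_1$ and $z\equiv bz_1$. Then $y^{-1}z\to y_1^{-1}P_aP_b^{-1}z_1$. Apply the inductive hypothesis to $y_1^{-1}P_a$ and to $P_b^{-1}z_1$, and then to the factor $y_2^{-1}z_2$ which appears in the middle. By the first paragraph, the derivations involved have total length less than $n$. This proves the assertion, and the lemma follows.
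\end{proof}

Thus two elements of $G$ with a common lower bound and a common upper bound have a least upper bound $g\vee h$. In particular, $ga\vee gb=gr$.

\subsection{Ideals and regions}\label{Sub:regions}

An \emph{ideal} is a non-empty subset $I\subseteq G$ which is closed downwards, and in which any two elements have an upper bound. Ideals are connected, and
\begin{equation}\label{Eq:corner}
ga,\ gb\in I\implies gr\in I.
\end{equation}
A \emph{region} of $I$ is a connected component $O$ of $G\setminus I$. It is closed upwards. An \emph{entry} of $O$ is an edge $(g,x)$ with $g\notin O$ and $gx\in O$; necessarily $g\in I$. The side $r_{\bar x}$, read from $g$, ends in $O$ and so contains exactly one entry of $O$. We denote this entry by $\sigma(g,x)$. If it is $(g,\bar x)$, then $I=\dn g$, and we call both edges \emph{terminal}. Otherwise $\sigma$ strictly increases the initial vertex. The \emph{base} $B(O)$ is the set of elements lying below the initial vertex of some entry. Note that $\sigma$ and $B(O)$ depend only on the set $O$.

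The entries of a region form a track in the sense of Dunwoody \cite{Dunwoody}, and this gives the following lemma. We shall often use it without comment.

\begin{lemma}\label{Lem:regions}
Let $O$ be a region of an ideal $I$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Either every entry of $O$ has a terminal $\sigma$-iterate, or any two entries have a common $\sigma$-iterate.
\item $B(O)$ is an ideal contained in $I$. The set $O$ is a region of every ideal which contains $B(O)$ and misses $O$.
\item If $J\not\subseteq I$ is an ideal, then $J\setminus I$ lies in a single region $O_I(J)$ of $I$, and $J\cap I\subseteq B(O_I(J))$.
\item The group $G_O$ is cyclic. If it is non-trivial, then it has a generator $p$, and there is $k\geq1$, such that $p\,\sigma^n(e)=\sigma^{n+k}(e)$ for every entry $e$ and all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\tau$ be a class of the equivalence relation on the entries of $O$ generated by $\sigma$. A $2$-cell which contains an entry of $O$ has its source in $I$ and its sink in $O$, and so has one entry on each side. By \eqref{Eq:corner}, one of these starts at the source, and then the other is its image under $\sigma$. Hence the indicator function of $\tau$ is a cocycle. As $X$ is simply connected, it is the coboundary of a function on $G$. This function is constant on $I$ and on $O$, so $\tau$ contains every entry.

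(2) The set $B(O)$ is directed by (1), and it contains every vertex outside $O$ which is adjacent to $O$.

(3) Any two elements of $J\setminus I$ have an upper bound in $J\setminus I$. Every element of $J\cap I$ lies below an element of $J\setminus I$.

(4) If there is a terminal entry, then $G_O$ fixes the greatest element of $B(O)$ and is trivial. Otherwise, for $h\in G_O$ we have $h\sigma^n(e)=\sigma^{n+k(h)}(e)$ for all large $n$, where $k(h)\in\Z$ is independent of $e$. The map $k$ is a homomorphism. It is injective since $G$ acts freely on edges.
\end{proof}

Let $w\in M$ with $a\not\leq w$. Then $(1,a)$ is an entry of a region of $\dn w$. Put $(g_n,x_n)=\sigma^n(1,a)$, stopping at a terminal entry if one is reached. Then
\begin{equation}\label{Eq:sequence}
g_{n+1}=g_nR_{n+1},\quad\text{where $R_{n+1}\not\equiv\varepsilon$ and $R_{n+1}x_{n+1}$ is a prefix of $r_{\bar x_n}$.}
\end{equation}
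We call $R_1,R_2,\dots$ the \emph{Adian sequence} of $w$. If it is finite, then its product is $w$.

\begin{example}\label{Ex:one}
Let $M=\pres{Mon}{a,b}{a=b^2ab}$ and $w\equiv ba$. The words equal to $w$ are the words $b^{2n+1}ab^n$. Hence $(g_n,x_n)=(b^{2n},a)$, and the Adian sequence is $b^2,b^2,\dots$.
\end{example}

\subsection{Division rings}\label{Sub:rings}

For a locally indicable group $L$, the Linnell ring $\cD_L\supseteq\Q L$ is a division ring \cite{JZLA}, and it contains $\cD_K$ for every $K\leq L$. Suppose that $N\trianglelefteq L$ and that $L/N$ is infinite cyclic, generated by the image of $t$. Then the powers of $t$ are independent over $\cD_N$, and $\cD_L$ is the Ore division ring of fractions of the skew Laurent ring $\cD_N[t^{\pm1}]$. Dimensions do not change on passing to a larger division ring, so we write $\cD$ for any sufficiently large one.

Let $\Delta_L$ be the augmentation ideal of $\Q L$. We put
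\[
e(L)=\dim \cD\otimes_{\Q L}\Delta_L,\qquad b(L)=\dim H_1(L;\cD).
\]
Thus $b(L)$ is the first $L^2$-Betti number. For $K\leq L$, we let $e(K,L)$ be the dimension of the subspace of $\cD\otimes_{\Q L}\Delta_L$ spanned by $\Delta_K$. If $L\neq1$, then $H_0(L;\cD)=0$ and $b(L)=e(L)-1$. The number $e$ is additive under free products, and equals the rank for free groups. We have $b(L)=0$ if $L$ is solvable. We also have $b(G)=0$, since $\chi(G\backslash X)=0$ and the Fox derivatives of the relator do not both vanish in $\Q G$.

\section{The tree of ideals}\label{Sec:tree}

\noindent Let $\cI$ be the set of all ideals. The regions of an ideal $I$ resemble the branches of a tree at a point, but two different ideals may have a region in common. We remove this ambiguity by choosing, in advance, where each region is to be attached.

\subsection{Walks}

A region $O$ is \emph{extendable} if some ideal contains $B(O)$ and meets $O$. Such an ideal is an \emph{extension} of $O$.

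\begin{lemma}\label{Lem:gamma}
One can choose an extension $\gamma(O)$ of every extendable region $O$ so that $\gamma(gO)=g\gamma(O)$ for all $g\in G$. On one region with trivial stabiliser, the extension may be prescribed arbitrarily.
\end{lemma}

\begin{proof}
It suffices to find a $G_O$-invariant extension when $G_O=\langle p\rangle\neq1$. Let $J$ be any extension. It contains the endpoint of some entry $e$. By \eqref{Eq:corner}, an extension containing the endpoint of an entry contains the endpoints of all its $\sigma$-iterates. Replacing $e$ by an iterate, we may therefore assume that $pe=\sigma^k(e)$ with $k\geq1$.

Let $h$ be the endpoint of $e$, and let $g_n$ be the initial vertex of $\sigma^n(e)$. Then $J_0=\bigcup_n\dn(h\vee g_n)$ is the least extension containing $h$. It contains $ph$, so $pJ_0\subseteq J_0$. Hence $\bigcup_{j\geq0}p^{-j}J_0$ is an invariant extension.
\end{proof}

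Fix such a choice $\gamma$. For ideals $J\neq I$, the \emph{step from $J$ towards $I$} is the ideal
\[
s_I(J)=\begin{cases}\gamma(O_J(I))&\text{if } J\subsetneq I,\\ B(O_I(J))&\text{if } J\not\subseteq I.\end{cases}
\]
In the first case $O_J(I)$ has base $J$ and extension $I$, so the step is defined. The \emph{walk from $J$ to $I$} is the transfinite sequence given by $J_0=J$ and $J_{\alpha+1}=s_I(J_\alpha)$. At a limit ordinal we take the union of the earlier terms which are contained in $I$. The walk stops when it arrives at $I$, which is not counted as a term. A term is \emph{inner} if it is contained in $I$, and \emph{outer} otherwise. All terms contain $J\cap I$.

Suppose that $I$ and $J$ contain an ideal $W$ and meet the same region of $W$. Then
\begin{equation}\label{Eq:progress}
J\not\subseteq I\implies B(O_I(J))\supsetneq W.
\end{equation}
Indeed, this base contains $J\cap I\supseteq W$. If it were $W$, then $O_I(J)$ would be the region of $W$ met by $J$, and so would meet $I$. It follows that the inner terms of a walk increase strictly, and hence that every walk arrives.

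If the walk has a last term $W$, and $W$ is outer, we say that it \emph{arrives through} $O_I(W)$. Two ideals different from $I$ lie in the same \emph{direction} at $I$ if their walks to $I$ have a term in common or arrive through the same region. A walk is determined from any of its terms onwards, so this is an equivalence relation. We denote it by $\sim_I$. We say that $I$ is \emph{between} $J$ and $J'$ if $J,J'\neq I$ and $J\not\sim_IJ'$.

\begin{proposition}\label{Prop:pretree}
If $I,I',J$ are distinct ideals, then $J\sim_II'$ or $J\sim_{I'}I$.
\end{proposition}

\begin{proof}
Suppose not. We show that the walks from $J$ to $I$ and to $I'$ coincide. This is a contradiction, since the first walk does not pass through $I'$ and the second does not pass through $I$. Let $W$ be a common term, so that $W\not\sim_II'$ and $W\not\sim_{I'}I$.

Suppose that $W\not\subseteq I$. Then $O_I(W)$ misses $I'$, for otherwise $O_I(I')=O_I(W)$ and $W\sim_II'$. Hence $W\not\subseteq I'$ and $O_I(W)\subseteq O_{I'}(W)$. By symmetry these regions are equal, so the next steps agree.

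Otherwise $W$ is contained in both $I$ and $I'$. If $O_W(I')\neq O_W(I)$, then $O_W(I')$ is a region of $I$ with base $W$. Then $s_I(I')=W$, which is excluded. So again the next steps agree. The two walks have the same inner terms, and so they also agree at limit ordinals.
\end{proof}

Proposition~\ref{Prop:pretree} says that $\cI$ is a \emph{pretree}. A pretree embeds canonically in a median pretree, its completion by flows \cite[\S3]{Bowditch}. Let $\cT$ consist of $\cI$ and the medians of triples from $\cI$. Then $G$ acts on the median pretree $\cT$, and we use the usual notation for its intervals and directions. Every direction contains an ideal, and a point $\xi\notin\cI$ has at least three directions. Such a point is determined by the direction in which it lies at each ideal. Hence $(\xi,\eta]$ contains an ideal whenever $\xi\notin\cI$ and $\eta\neq\xi$.

\begin{lemma}\label{Lem:between}
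Every term of the walk from $J$ to $I$ lies in $[J,I]$.
\end{lemma}

\begin{proof}
Let $K\neq J$ be a term, and let $W$ be an earlier term. If $W$ is inner, then $K$ contains $W$ and meets $O_W(I)$. Thus $O_W(K)=O_W(I)$. If $W$ is outer, then $K$ contains the base of $O_I(W)$, and we claim that $K$ misses $O_I(W)$. This is clear if $K$ is inner. Otherwise $K=\gamma(O_{W'}(I))$ for the preceding inner term $W'$, and $O_I(W)$ and $O_{W'}(I)$ are different regions of $W'$. Thus $O_K(W)=O_I(W)$. It follows that the walk from $J$ to $K$ is an initial segment of the walk from $J$ to $I$.

If $K$ is inner, then the walk from $I$ to $K$ arrives at once through $O_K(I)$. The walk from $J$ can only arrive at $K$ through a region which misses $I$. If $K$ is outer, then the walk from $J$ to $K$ has last term $W'\subsetneq K$. By \eqref{Eq:progress}, every inner term of the walk from $I$ to $K$ strictly contains $W'$. In both cases $J\not\sim_KI$.
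\end{proof}

\subsection{Stabilisers of directions}

The stabiliser of a direction at $\xi$ is taken inside $G_\xi$.

\begin{lemma}\label{Lem:solvable}
The stabiliser of a direction at an ideal $I$ is solvable.
\end{lemma}

\begin{proof}
If the walks from this direction arrive through $O$, then the stabiliser lies in $G_O$. If they have an inner last term $W$, then it lies in $G_O$ for $O=O_W(I)$. In both cases it is cyclic.

Otherwise the inner terms form a well-ordered chain with no last element, and each element of the stabiliser maps a final segment of this chain onto a final segment. Germs of such isomorphisms form a cyclic group. Indeed, we may assume that the order type is $\omega^\alpha$, and then the isomorphisms are the maps $\mu+\zeta\mapsto\nu+\zeta$. Such a map is eventually the identity if $\alpha$ is a limit ordinal. If $\alpha=\alpha'+1$, it eventually adds a fixed integer to the coefficient of $\omega^{\alpha'}$. Finitely many elements with trivial germ fix a common inner term $W$, hence fix $O_W(I)$, and so generate a cyclic group. The stabiliser is therefore metabelian.
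\end{proof}

For the other points of $\cT$ we use the \emph{cones} $C_g=\{I\in\cI\mid g\in I\}$. These are convex in $\cI$: if $J,J'\in C_g$ and $g\notin I$, then $O_I(J)=O_I(J')$, so $I$ is not between $J$ and $J'$. The cones cover $\cI$, and $C_{gx}\subseteq C_g$. As $G$ is connected, we obtain:
\begin{equation}\label{Eq:straddle}
\text{if $\varnothing\neq S\subsetneq\cI$, then some cone meets both $S$ and $\cI\setminus S$.}
\end{equation}

\begin{lemma}\label{Lem:steiner}
At a point $\xi\in\cT\setminus\cI$, at most one direction has non-solvable stabiliser.
\end{lemma}

\begin{proof}
A subgroup which fixes $\xi$ and an ideal is solvable, by Lemma~\ref{Lem:solvable}. Call an ideal $I$ \emph{adjacent} to $\xi$ if $(\xi,I)$ contains no ideal. Each direction contains at most one adjacent ideal, and if it contains one then its stabiliser is solvable. Let $d$ be a direction with non-solvable stabiliser. We show that every other direction contains an adjacent ideal.

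Say that a property holds \emph{near $\xi$} if it holds for all ideals in some interval $(\xi,\eta]$ with $\eta\in d$. Let $E$ be the set of $g\in G$ which belong to all ideals near $\xi$. By convexity, $g\in E$ whenever $C_g$ meets both $d$ and its complement; call such a $g$ \emph{straddling}. The set $E$ is closed downwards, and under joins of pairs with a common lower bound. By induction along paths, its connected components are ideals. It is non-empty by \eqref{Eq:straddle}. It is not connected, since the stabiliser of $d$ fixes no ideal.

Let $g$ be straddling, and let $B$ be its component in $E$. Take $g'\in E\setminus B$, and let $O$ be the region of $B$ containing $g'$. For $I$ near $\xi$ we have $O_B(I)=O$, and so $I\cap B\subseteq B(O)$. Hence $B(O)=B$, and the walk from $I$ to $B$ arrives at once through $O$. We claim that
\begin{equation}\label{Eq:collar}
\text{every ideal which contains $g$ and meets $O$ lies in $d$.}
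\end{equation}
Such an ideal contains the endpoint $h$ of an entry of $O$. These endpoints are neighbours of $B$, so they are not in $E$. Hence each $C_h$ lies in $d$ or misses $d$. The cones belonging to the endpoints of $e$ and $\sigma(e)$ intersect. Some $C_h$ meets $d$, since the ideals near $\xi$ contain $g$ and $g'$. By Lemma~\ref{Lem:regions}(1), all the $C_h$ lie in $d$. This proves \eqref{Eq:collar}.

Let $J\in C_g\setminus d$. Suppose first that $B\in d$. Then every $I$ near $\xi$ lies between $J$ and $B$, and contains $B$ by convexity. So the walk from $J$ to $B$ arrives through $O$. Let $K$ be its first term which meets $O$. By \eqref{Eq:collar} we have $K\in d$, so we may take $I\in(\xi,K)$. As $I\setminus B\subseteq O$, the steps towards $I$ and towards $B$ agree at all terms before $K$. Thus $J\sim_IK$, although $I$ is between $J$ and $K$. This contradiction shows that $B\notin d$.

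If $J\neq B$, then by Lemma~\ref{Lem:between} the walk from $J$ to $B$ avoids $d$. By \eqref{Eq:collar} it does not arrive through $O$. So $B$ lies between $J$ and the ideals near $\xi$. We have shown that $B\in[J,\xi)$ for every $J\in C_g\setminus d$. Any ideal in $(\xi,B)$ would be such a $J$, so $B$ is adjacent to $\xi$. Moreover, $C_g$ meets only $d$ and the direction of $B$.

Let $S$ consist of the ideals in $d$ and in the directions of all the components $B$ obtained in this way. A cone which meets $d$ lies in $S$. A cone $C_h$ which meets the direction of $B$ and some other direction contains $B$, by convexity. Then $h\in E$, so $C_h$ meets $d$. Thus every cone which meets $S$ lies in $S$, and $S=\cI$ by \eqref{Eq:straddle}.
\end{proof}

\section{Subgroups of $G$}\label{Sec:groups}

\noindent Let $\cP$ be the smallest class of finitely generated groups with the following two properties. It contains the finitely generated free groups. It contains a finitely generated group $H$ whenever there is a surjection $H\to\Z$ such that all finitely generated subgroups of the kernel are in $\cP$. We prove that the finitely generated subgroups of $G$ lie in $\cP$, using the towers of Howie \cite{Howie}. Cocycles are also carried across one-relator extensions, in an approximate sense, in Son's proof that one-relator groups are sofic \cite{Son}.

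\subsection{Towers}

Let $Z$ be a finite $2$-complex and $\phi$ an integral $1$-cocycle. The cover $Z_\phi$ has vertex set $Z^0\times\Z$, and the lift of an edge $e$ starting at \emph{level} $n$ ends at level $n+\phi(e)$. Consider the game in which we repeatedly choose $\phi$, and an opponent replaces $Z$ by a finite subcomplex of $Z_\phi$. We can \emph{force} a property if we have a strategy under which every play reaches it in finitely many moves. Strategies pull back along cellular maps. In particular, they can be played one after another. Also, $\phi$ may be replaced by a non-zero multiple $k\phi$, because $Z_{k\phi}$ is a union of copies of $Z_\phi$.

Suppose that $Z$ maps to $G\backslash X$. We call $Z$ \emph{unwindable} if, for every closed path which is non-trivial in $G$, we can force that it has no closed lift. If for some $\phi$ all finite subcomplexes of $Z_\phi$ are unwindable, then so is $Z$.

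\begin{lemma}\label{Lem:edges}
In a graph, every essential closed path can be unwound. A complex obtained by adding edges to an unwindable complex $Z$ is unwindable.
\end{lemma}

\begin{proof}
In a graph we may assume that the path is cyclically reduced. Always play a cocycle which is non-zero on every simple cycle. Then a closed lift passes through more vertices than the path did, and this can happen only boundedly often.

For the second assertion, we use induction on the number of times that the path $\ell$ traverses a new edge. If it never does, we unwind it in $Z$. A \emph{pinch} is a cyclic subpath $e\alpha e^{-1}$, with $e$ new and $\alpha$ a closed path in $Z$. If $\alpha$ is non-trivial in $G$, we unwind $\alpha$. Otherwise we unwind the path obtained from $\ell$ by deleting the pinch. When this has been done for each pinch, no closed lift of $\ell$ has a pinch. The closed lifts then remain essential in the graph obtained by collapsing each component lying over $Z$ to a point. We pull back a strategy for this graph.
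\end{proof}

A $2$-cell may impose a linear condition on our moves. We isolate this difficulty in a variant of the game. An \emph{end} is a finite list of closed paths in $Z$ with a common base vertex. Its \emph{sum} is the $1$-cycle obtained by adding them. A \emph{link} is a pair of ends. A position is a finite complex with finitely many links. A move consists of a cocycle $\phi$ such that $\phi(s)+\phi(s')=0$ for the sums $s,s'$ of each link, together with an integer \emph{shift} for each link. An end or a link \emph{survives} if $\phi$ vanishes on all its paths. A surviving link with shift $k$ has a lift for each $n$, which pairs the lifts of its ends at levels $n$ and $n+k$. The opponent keeps a finite subcomplex of $Z_\phi$ and some of the lifted links in it.

\begin{lemma}\label{Lem:links}
If $Z$ is unwindable and every end contains a path which is non-trivial in $G$, then we can force that no link remains.
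\end{lemma}

\begin{proof}
We assign ordinal ranks to connected complexes $C$ with ends. The rank is $0$ if some cocycle $\psi_C$ is non-zero on the sum of every end. Otherwise it is the least $\rho$ such that, for some cocycle $\psi_C$, every finite connected subcomplex of $C_{\psi_C}$ has rank less than $\rho$. Here the subcomplex carries the lifts of surviving ends which it contains. The rank does not increase on deleting ends, or on pulling back along a map. By hypothesis, every component of $Z$ has a rank. We prove the lemma for all positions with this property, by induction on the largest rank $\rho$.

Let $\rho=0$. We wish to play $\lambda_C\psi_C$ on each component $C$, with all $\lambda_C\neq0$, as then no link survives. Each link prescribes a ratio $\lambda_C/\lambda_{C'}\in\Q^\times$. Write these ratios as monomials in finitely many rational numbers. For each of these numbers, play $\phi=0$, with its exponents as shifts. Afterwards the product of the ratios around any cycle of links is $1$, and suitable integers $\lambda_C$ exist.

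Let $\rho>0$, and \emph{mark} the components of rank $\rho$. Give an end \emph{drop} $1$ if it lies in a marked component $C$ and $\psi_C$ vanishes on its sum. Give all other ends drop $0$. Play $\phi=0$, with shifts chosen so that the level minus the drop is the same for both ends of each lifted link. Call this number the height of the link, and call the level of a component its height. In all later positions, we pull back the heights, the marks, the drops and the cocycles $\psi_C$ from this position.

We treat the heights $h$ in decreasing order. Suppose that all components of height greater than $h$ have rank less than $\rho$. Call the components and links of height at least $h$ \emph{active}. An end in an active component belongs to an inactive link exactly when it has drop $1$ and the component has height $h$. Form a new position from the active components and links by mapping each marked component $C$ of height $h$ to a circle, by a map which represents $\psi_C$. These circles have rank $0$. By induction we can remove all links from the new position.

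Pull this strategy back, playing zero on the inactive components. The pulled-back cocycles vanish on the sums of the ends of drop $1$ and height $h$, since these sums map to null-homologous cycles in circles or lines. So the moves are legal, and they remove all active links. Some marked components of height $h$ may still lie over circles rather than lines. We now play $\psi_C$ on them, which is legal as all their remaining ends have drop $1$. Every marked component of height $h$ then maps to the corresponding cover $C_{\psi_C}$, and so has rank less than $\rho$.

When all heights have been treated, all ranks are less than $\rho$, and the inductive hypothesis finishes the proof.
\end{proof}

\begin{lemma}\label{Lem:cell}
Let $Y$ be obtained from an unwindable complex $Z$ by adding an edge $e$, and a $2$-cell whose boundary spells the relator and traverses $e$. Then $Y$ is unwindable.
\end{lemma}

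\begin{proof}
We use induction on the number $n$ of traversals of $e$. If $n=1$, then $Y$ deformation retracts to $Z$, and we pull back strategies from $Z$.

Let $n\geq2$. A \emph{stage} is a complex obtained from an unwindable complex by adding edges $e_i$ and cells $c_i$ spelling the relator, where $c_i$ traverses $e_i$ exactly $n$ times and traverses no other $e_j$. Thus $Y$ is a stage. Say that $c_i$ \emph{survives} a move if each of its lifts uses only one lift of $e_i$. If $c_i$ does not survive, order its lifts by level. Each lift traverses its highest lift of $e_i$ fewer than $n$ times, and lower lifts do not use this edge. So after a move, the new complex is obtained from a stage, formed with the surviving cells, by adding edges and by extensions covered by the inductive hypothesis. We may therefore discard the cells which do not survive, together with their edges $e_i$. It suffices to force that no cell remains.

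Suppose that the exponent sum of $e$ is non-zero. Then every cocycle on the part over $Z$ has a non-zero multiple which extends to the whole stage. So we can unwind any path in $Z$ which is non-trivial in $G$. If $e$ is traversed in both directions, we unwind the subpath between two consecutive opposite traversals. It spells a proper non-empty cyclic subword of the relator. If the boundary is $e\alpha_1\cdots e\alpha_n$, then some $\alpha_1^{-1}\alpha_j$ is non-trivial in $G$, since otherwise $e\alpha_1$ would be a non-trivial element of finite order. We unwind that path. In both cases a surviving cell would give a closed lift of the unwound path, so no cell remains.

Suppose that the exponent sum is zero. If two cyclically consecutive traversals have the same direction, then the cell does not survive the cocycle which is $1$ on $e$ and $0$ elsewhere. Otherwise the boundary is $e\alpha_1e^{-1}\beta_1\cdots e\alpha_ke^{-1}\beta_k$, where the $\alpha_i$ and $\beta_i$ are closed paths which are non-trivial in $G$. The game on stages is then the game of Lemma~\ref{Lem:links}, for the link with ends $(\alpha_i)$ and $(\beta_i)$. The shifts are the values of the cocycle on the edges over $e$.
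\end{proof}

\begin{proposition}\label{Prop:P}
Every finitely generated subgroup of $G$ lies in $\cP$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{Lem:edges} and~\ref{Lem:cell}, the complex $G\backslash X$ is unwindable. Unwind all proper non-empty cyclic subwords of the relator. In every position the cells can be ordered so that each contains an edge which no earlier cell uses. Indeed, this property is preserved by a move if we order the lifts of each cell by level and take highest lifts of the chosen edges. In a final position the boundary of every cell is embedded. Such a position therefore collapses to a graph.

We show by induction along the strategy that $H\leq G$ lies in $\cP$ if it is finitely generated and its inclusion factors, up to conjugacy, through the fundamental group of a component of a position $Y$. If $Y$ is final, then $H$ is free. Otherwise our move $\phi$ induces a homomorphism $H\to\Z$. A finitely generated subgroup of its kernel is finitely presented, so its inclusion factors through a finite subcomplex of $Y_\phi$. It lies in $\cP$ by induction. Hence $H\in\cP$, whether or not the homomorphism is trivial.
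\end{proof}

\subsection{Closures}

The results of this subsection allow us to replace dimensions by subgroups.

\begin{lemma}\label{Lem:slab}
Let $L$ be locally indicable, let $L\to\Z$ have kernel $N$, and suppose that $t\in L$ maps to $1$. For a finite set $S\subseteq N$, put $K=\langle S,t\rangle$ and $K_n=\langle t^jSt^{-j}\mid0\leq j<n\rangle$. Then
\[
e(K_n,N)\leq n\,(e(K,L)-1)+O(1).
\]
\end{lemma}

\begin{proof}
The module $\Delta_L/\Q L(t-1)$ is isomorphic to $\Delta_N$, with $t$ acting by conjugation. So $\cD_N\otimes_{\Q N}\Delta_N$ is a module over $\cD_N[t^{\pm1}]$, and its localisation is the quotient of $\cD_L\otimes_{\Q L}\Delta_L$ by the line spanned by $t-1$. The submodule generated by $S-1$ thus has rank $k=e(K,L)-1$. Choose $k$ independent generators. Each other generator has a non-zero multiple in the submodule which they generate. Hence the elements $t^j(s-1)$, with $s\in S$ and $0\leq j<n$, span a $\cD_N$-space of dimension at most $nk+O(1)$.
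\end{proof}

\begin{proposition}\label{Prop:closure}
Let $L=H*F$, where $H\leq G$ is finitely generated and $F$ is free of finite rank. Every finitely generated $K\leq L$ is contained in a finitely generated $K'\leq L$ with $e(K')=e(K,L)$.
\end{proposition}

\begin{proof}
For free $L$ this is Jaikin-Zapirain's theorem \cite[Theorem~1.1]{JZ}: one takes for $K'$ the $L^2$-closure of $K$. In general we use induction on the construction of $H$ in $\cP$. It is enough to achieve $e(K')\leq e(K,L)$.

Extend the given surjection $H\to\Z$ to $L*\langle t\rangle$ by sending $F$ to $0$ and $t$ to $1$. By Kurosh's theorem, the kernel $N$ is the free product of $N\cap H$ and a free group. So $N$ is a directed union of subgroups to which the inductive hypothesis applies. Write $\langle K,t\rangle=\langle S,t\rangle$ with $S\subseteq N$ finite, and put $e_n=e(K_n,N)$, with $K_n$ as in Lemma~\ref{Lem:slab}. By that lemma, there is an $n$ with $e_n-e_{n-1}\leq e(K,L)$. By induction, $K_n$ lies in a finitely generated $N_0\leq N$ with $e(N_0)=e_n$.

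Let $K^*=\langle N_0,t\rangle$. Modulo $t-1$, the space $\cD\otimes\Delta_{K^*}$ is a quotient of $\cD\otimes\Delta_{N_0}$ in which
\[
t(y-1)=tyt^{-1}-1\qquad (y\in K_{n-1}).
\]
Choose $e_{n-1}$ such elements $y$ with the $y-1$ independent in $\cD\otimes\Delta_{N_0}$. The matrix of the corresponding relations is $tU-U'$, where $U$ and $U'$ have entries in $\cD_N$ and $U$ has independent rows. Comparing top coefficients in $t$ shows that $tU-U'$ has independent rows. Hence $e(K^*)\leq1+e_n-e_{n-1}\leq1+e(K,L)$.

By Kurosh's theorem, $(K^*\cap L)*\langle t\rangle$ is a free factor of $K^*$. So $K'=K^*\cap L$ is finitely generated, and $e(K')\leq e(K,L)$.
\end{proof}

\section{Counting directions}\label{Sec:count}

\noindent Let $I_0=\bigcup_n\dn a^n$. This is an ideal fixed by $a$. For each coset $g\langle a\rangle$, attach a new leaf to $\cT$ at the point $gI_0$. Each leaf is a new direction at that point, with cyclic stabiliser. We identify the set of leaves with $G/\langle a\rangle$.

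Let $\Phi$ be a set of leaves. A point of $\cT$ is a \emph{branch point} of $\Phi$ if at least three directions at it meet $\Phi$. If $\Phi$ is finite and $|\Phi|\geq2$, then $\Phi$ spans a finite tree. Writing $\deg_\Phi\xi$ for the number of directions at $\xi$ which meet $\Phi$, we have
\begin{equation}\label{Eq:leaves}
\sum_{\xi}(\deg_\Phi\xi-2)=|\Phi|-2,
\end{equation}
where the sum is over the branch points of $\Phi$.

For an \emph{ideal} $I$ which is a branch point of $\Phi$, let $V_I(\Phi)$ be the space of rational combinations, with coefficient sum zero, of the directions at $I$ which meet $\Phi$. Put $V(\Phi)=\bigoplus_IV_I(\Phi)$. This space increases with $\Phi$, and $gV(\Phi)=V(g\Phi)$.

\begin{proposition}\label{Prop:index}
Let $H\leq G$ be finitely generated. Let $\Omega$ be a union of finitely many $H$-orbits of leaves, of which $m$ are free. Then
\[
\dim\cD\otimes_{\Q H}V(\Omega)\leq2m+4b(H).
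\]
\end{proposition}

\begin{proof}
We may assume that $|\Omega|\geq3$. We use induction on the construction of $H$ in $\cP$.

Suppose that $H$ is free on $h_1,\dots,h_n$. For a finite set $\Phi\subseteq\Omega$, put $\Phi_i=\Phi\cap h_i^{-1}\Phi$. Choose $\Phi$ so that every $|\Phi_i|\geq2$, and so that it spans a connected subgraph of the Schreier graph of each orbit, containing a cycle if the orbit is not free. Such sets exhaust $\Omega$, so it suffices to bound the span of $V(\Phi)$. We have $|\Phi|-\sum_i|\Phi_i|\leq m$.

Let $\Lambda$ be the graph whose vertices are the branch points of $\Phi$, with an edge from $\xi$ to $h_i\xi$ for each branch point $\xi$ of $\Phi_i$. Define a graph $\Lambda'\to\Lambda$ in the same way, using the directions at these points which meet $\Phi$ and $\Phi_i$, respectively. For a component $\Gamma$ of $\Lambda$, with preimage $\Gamma'$, put $c(\Gamma)=\chi(\Gamma')-2\chi(\Gamma)$. By \eqref{Eq:leaves},
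\begin{equation}\label{Eq:euler}
\sum_\Gamma c(\Gamma)=(|\Phi|-2)-\sum_i(|\Phi_i|-2)\leq m+2b(H).
\end{equation}

The graphs $\Lambda$ and $\Lambda'$ are subgraphs of Schreier graphs of $H$. So the fundamental groups of their components embed in the stabilisers of points and of directions. Let $\rho$ be the rank of $\pi_1(\Gamma)$, and let $f$ be the number of components of $\Gamma'$ which are trees. If $\rho=0$, then different directions at a vertex lie in different components of $\Gamma'$. Thus $f\geq3$, and $c(\Gamma)=f-2>0$. Let $\rho\geq1$. The components of $\Gamma'$ with negative Euler characteristic consist of directions with non-solvable stabiliser. By Lemmas~\ref{Lem:solvable} and~\ref{Lem:steiner}, their union embeds in $\Gamma$. Hence $\chi(\Gamma')\geq\chi(\Gamma)$, and $c(\Gamma)\geq0$.

Now suppose that the vertices of $\Gamma$ are ideals. By Lemma~\ref{Lem:solvable}, $c(\Gamma)=f+2\rho-2$. Let $L=\pi_1(\Gamma)$, acting on the directions at a base vertex. Transport all vertices of $\Gamma'$ to this vertex along a maximal tree of $\Gamma$. This shows that the contribution of $\Gamma$ to $V(\Phi)$ lies in the image of $\cD\otimes_{\Q L}U$, where $U$ is the kernel of the augmentation
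\[
\bigoplus_j\Q[L/L_j]\to\Q,
\]
and the $L_j$ are the fundamental groups of the components of $\Gamma'$. The exact sequence
\[
H_1(L;\cD)\to\cD\otimes_{\Q L}U\to\cD^f\to H_0(L;\cD)\to0
\]
gives $\dim\cD\otimes_{\Q L}U\leq f+\rho-1$, and this is at most $2c(\Gamma)$. Together with \eqref{Eq:euler}, this proves the proposition for free $H$.

For the inductive step, let $H\to\Z$ have kernel $N$, and let $t$ map to $1$. Let $v_1,\dots,v_k\in V(\Phi)$ be independent in $\cD\otimes_{\Q H}V(\Omega)$, where $\Phi\subseteq\Omega$ is finite. Let $\omega_1,\dots,\omega_l$ represent the orbits in $\Omega$. Choose a finite set $S\subseteq N$ with the following properties: $H=\langle S,t\rangle$; each element of $\Phi$ has the form $st^j\omega_i$ with $s\in S$; and each stabiliser $H_{\omega_i}$ is generated by an element $st^j$ with $s\in S$. By Lemma~\ref{Lem:slab} and Proposition~\ref{Prop:closure}, there are finitely generated groups $H_n\leq N$ such that
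\[
t^jSt^{-j}\subseteq H_n\quad(0\leq j<n),\qquad b(H_n)\leq n\,b(H)+O(1).
\]

Let $\Omega_n=H_n\cdot\bigcup_{0\leq j<n}t^j\Phi$. With boundedly many exceptions, its $H_n$-orbits are those of points $t^j\omega_i$ with $0\leq j<n$. If $1\neq H_{\omega_i}\leq N$, then the orbits of these points are not free. If $H_{\omega_i}\not\leq N$, then these points lie in boundedly many orbits. So $\Omega_n$ has at most $nm+O(1)$ free orbits.

The $nk$ elements $t^jv_i$, with $0\leq j<n$, lie in $V(\Omega_n)$. Their images in $\cD\otimes_{\Q H}V(\Omega)$ are independent over $\cD_N$, because the powers of $t$ are. So they are independent in $\cD_{H_n}\otimes_{\Q H_n}V(\Omega_n)$. By the inductive hypothesis, $nk\leq2nm+4n\,b(H)+O(1)$. Divide by $n$, and let $n\to\infty$.
\end{proof}

Call a direction \emph{occupied} if it contains a leaf.

\begin{corollary}\label{Cor:index}
Let $I$ be an ideal with at least three occupied directions. Then each of them has non-trivial stabiliser, and $b(G_I)=0$.
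\end{corollary}

\begin{proof}
Take $H=G$ and $\Omega=G/\langle a\rangle$. Then $m=b(G)=0$, so $\cD\otimes_{\Q G}V(\Omega)=0$. Hence its direct summand $\cD\otimes_{\Q G_I}V_I(\Omega)$ is zero. In particular $G_I\neq1$. Let $\Sigma$ be the set of occupied directions at $I$. The sequence $0\to V_I(\Omega)\to\Q\Sigma\to\Q\to0$ shows that $\cD\otimes_{\Q G_I}\Q\Sigma=0$, so $\Sigma$ has no free orbit. It also shows that $H_1(G_I;\cD)$ is a quotient of a sum of spaces $H_1(G_d;\cD)$, with $d\in\Sigma$. These vanish by Lemma~\ref{Lem:solvable}.
\end{proof}

Corollary~\ref{Cor:index} holds for every choice of $\gamma$ in Lemma~\ref{Lem:gamma}. We now use this freedom.

\section{The divisibility problems}\label{Sec:div}

\subsection{Periodicity}\label{Sub:period}

Let $w$ be a positive word with $a\not\leq w$ whose Adian sequence is infinite. Let $O$ be the region of $\dn w$ containing $a$, and put $B=B(O)$. This ideal has no greatest element, so $w\notin B$. Let $O'$ be the region of $B$ containing $w$. Then $O'\neq O$, and $B(O')=B$ by Lemma~\ref{Lem:regions}(3).

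\begin{proposition}\label{Prop:periodic}
The groups $G_O$ and $G_{O'}$ are non-trivial subgroups of $G_B$, and $b(G_B)=0$.
\end{proposition}

\begin{proof}
Suppose that $G_{O'}=1$. The ideal $I=wI_0$ is an extension of $O'$, so we may choose $\gamma(O')=I$. The set $I\setminus\dn w$ lies in the region of $\dn w$ which has terminal entries. Hence $O$ is a region of $I$. As $a\in I_0$, we have $s_I(I_0)=B$ and $s_I(B)=I$. So the direction of $I_0$ at $I$ is occupied, and its stabiliser lies in $G_{O'}=1$. The group $G_I$ contains $waw^{-1}$, so this direction has infinitely many translates at $I$. This contradicts Corollary~\ref{Cor:index}.

Now let $\gamma$ be arbitrary. The walks from $I_0$ and from $wI_0$ to $B$ arrive through $O$ and $O'$, respectively. So these regions give two occupied directions at $B$, with stabilisers $G_O$ and $G_{O'}$. If there is a third occupied direction, then Corollary~\ref{Cor:index} finishes the proof. If not, then $G_O$ has index at most $2$ in the infinite group $G_B$, and the result is clear.
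\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:B}]
By Proposition~\ref{Prop:periodic} and Lemma~\ref{Lem:regions}(4), there are $p\in G$ and $k\geq1$ with $(g_{n+k},x_{n+k})=(pg_n,x_n)$ for all large $n$. Hence $R_{n+k}\equiv R_n$ for all large $n$.
\end{proof}

\subsection{Traps}

Periodicity is not yet enough for an algorithm, as we cannot tell from an initial segment that the period will persist. The vanishing of $b(G_B)$ supplies what is missing.

Let $\cA$ be a finite deterministic partial automaton over $\{a,b\}$ with an initial state $y_0$. Call $\cA$ \emph{closed} if, at every state where both letters can be read, the words $r_a$ and $r_b$ can be read and lead to the same state. An \emph{exit} is a triple $(g,y,x)$, where $g\in G$, and $y$ is a state at which $\bar x$ can be read but $x$ cannot. Suppose that $r_{\bar x}$ cannot be read at $y$. Let $R$ be its longest readable prefix, and let $x'$ be the next letter. If $(gR,yR,x')$ is an exit, we call it the \emph{successor} of $(g,y,x)$.

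A \emph{trap} for a word $w$ is a closed automaton, together with a prefix $w_0x$ of $w$ such that $w_0$ can be read at $y_0$, with the following property:
\begin{itemize}[label=($*$)]
\item The triples $(1,y_0,a)$ and $(w_0,y_0w_0,x)$ are exits, each has an infinite sequence of successors, and the two sequences have no triple in common.
\end{itemize}

Condition ($*$) is decidable. Indeed, the pairs $(y,x)$ in each sequence range over a finite set, so we can find the cycle which they eventually enter. If the two cycles differ, then the sequences do not meet. Otherwise choose a pair on the common cycle. It occurs in the two sequences with group elements $gp^i$ and $g'p^j$ ($i,j\geq0$), where $g$, $g'$ and $p$ can be computed. The sequences meet if and only if $g^{-1}g'\in\langle p\rangle$, and this is decidable by McCool's theorem.

\begin{example}
In Example~\ref{Ex:one}, take the automaton with one state and a loop labelled $b$. The two sequences have group elements $b^{2n}$ and $b^{2n+1}$, so this is a trap for $ba$.
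\end{example}

\begin{lemma}\label{Lem:sound}
If $w$ has a trap, then $a$ and $w$ have no common right multiple. In particular, $a\not\leq w$.
\end{lemma}

\begin{proof}
Call a word \emph{trapped} if it has a factor $x^{-1}\pi x'$ of the following kind: $\pi$ labels a path in $\cA$ from $y$ to $y'$, which may use edges in either direction; some triple $(g,y,x)$ lies in the first sequence; and $(g\pi,y',x')$ lies in the second. The word $a^{-1}w$ is trapped. By Lemma~\ref{Lem:rev}, it suffices to show that every trapped word reverses in one step to a trapped word.

If a reversing rule applies inside $\pi$, then we apply it. As $\cA$ is deterministic and closed, the result is again a path from $y$ to $y'$, with the same value in $G$. Otherwise $\pi$ is a positive word followed by a negative word. It is non-empty, since otherwise the two exits would coincide. Suppose that it begins with a positive letter. This letter is $\bar x$, say $\pi\equiv\bar x\pi_1$. Let $(gR,yR,x_1)$ be the successor of $(g,y,x)$, and write $R\equiv\bar xR_1$. Applying $x^{-1}\bar x\to P_xP_{\bar x}^{-1}$ gives a word with the factor $x_1^{-1}(R_1^{-1}\pi_1)x'$, which is trapped. The case in which $\pi$ ends with a negative letter is symmetric.
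\end{proof}

\begin{proposition}\label{Prop:complete}
If $a\not\leq w$ and the Adian sequence of $w$ is infinite, then $w$ has a trap.
\end{proposition}

\begin{proof}
Keep the notation of \S\ref{Sub:period}, and let $p$ and $q$ generate $G_O$ and $G_{O'}$. By Proposition~\ref{Prop:periodic} we have $e(G_B)=1$. Hence $e(\langle p,q\rangle,H)=1$ for some finitely generated $H\leq G_B$ containing $p$ and $q$. By Proposition~\ref{Prop:closure}, there is a finitely generated $K\leq G_B$ with $p,q\in K$ and $b(K)=0$.

Let $X_B$ be the full subcomplex of $X$ on $B$. It is simply connected. Indeed, the vertices of a closed path can be joined by positive paths to a common upper bound in $B$. As $M$ embeds in $G$, two positive paths with the same endpoints differ by applications of the relation, and these take place inside $B$. So $K\backslash X_B$ has fundamental group $K$.

Let $(w_0,x)$ be the edge by which the path $w$ enters $O'$. Consider two infinite positive paths in $B$ starting at $1$. The first is $R_1R_2\cdots$. The second follows $w_0$, and then passes in the same way through the initial vertices of the edges $\sigma^n(w_0,x)$. By Lemma~\ref{Lem:regions}(4), both have finite image in $K\backslash X_B$. Let $Y_0\subseteq K\backslash X_B$ be a finite connected graph which contains these images and whose fundamental group surjects onto $K$.

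Since $H_1(K;\cD)=0$, we can kill $H_1(Y_0;\cD)$ by attaching finitely many van Kampen diagrams which map to $K\backslash X_B$. By folding \cite{LW}, the resulting map to $K\backslash X_B$ factors as a $\pi_1$-surjection onto a finite connected complex $Y$, followed by an immersion. Thus $H_1(Y;\cD)=0$, and so $\chi(Y)\geq0$. The $1$-skeleton of $Y$ is a deterministic automaton. Each vertex is the source of at most one $2$-cell, and the sink of at most one.

Repeatedly delete a vertex which has no outgoing edge, together with the edges and the cell ending at it. This does not decrease $\chi-\kappa$, where $\kappa$ is the number of components. Indeed, if the vertex is isolated, then $\chi$ and $\kappa$ both drop by $1$. If it has one incoming edge, then no cell ends at it, as $r_a$ and $r_b$ end with different letters, and nothing changes. If it has two incoming edges and a cell, then again nothing changes. If it has two incoming edges and no cell, then $\chi$ rises by $1$, and $\kappa$ by at most $1$. The two infinite paths are never touched.

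We arrive at a non-empty complex $Y'$ with $\chi(Y')\geq\kappa(Y')-1\geq0$, in which every vertex has an outgoing edge. Count each edge at its initial vertex and each cell at its source. We find that $-\chi(Y')$ is the number of vertices which have two outgoing edges and are not the source of a cell. So there are no such vertices, and the $1$-skeleton $\cA$ of $Y'$ is closed.

Let $y_0$ be the image of $1$. Every word which can be read at $y_0$ represents an element of $B$, and both infinite paths can be read. Hence the two sequences in ($*$) exist, and they follow the edges $\sigma^n(1,a)$ and $\sigma^n(w_0,x)$. These are entries of the disjoint regions $O$ and $O'$, so the sequences do not meet.
\end{proof}

\subsection{The main theorem}\label{Sub:proof}

\begin{proof}[Proof of Theorem~\ref{Thm:A}]
First let $M$ be as above. Given a positive word $w$, we search in parallel for:
\begin{enumerate}[label=(\roman*)]
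\item a derivation of $w=aw'$ for some word $w'$;
\item a finite sequence $(g_0,x_0)=(1,a),\dots,(g_k,x_k)$ satisfying \eqref{Eq:sequence}, with $g_k=w$;
\item a trap for $w$.
\end{enumerate}
One of the searches succeeds, by \S\ref{Sub:regions} and Proposition~\ref{Prop:complete}. In case (iii) we have $a\not\leq w$ by Lemma~\ref{Lem:sound}. The same holds in case (ii). Indeed, if $g_nx_n\leq w$ and $n<k$, then $g_nr\leq w$ by \eqref{Eq:corner}, and so $g_{n+1}x_{n+1}\leq w$; but $g_kx_k\not\leq w$. Thus left divisibility by $a$ is decidable, and so by symmetry is left divisibility by $b$. As $M$ is left cancellative, we can divide by a word one letter at a time. Right divisibility follows on reading all words backwards.

Next, consider a cycle-free relation $u=v$ over $\{a_1,\dots,a_n\}$. Put
\[
\theta(a_i)\equiv\lambda_i\,b\,a^{n+3}\,b\,a^i\,b^{n+1-i}\,\mu_i,
\]
where the letters $\lambda_i,\mu_i\in\{a,b\}$ are chosen so that $\theta(u)=\theta(v)$ is cycle-free. The code words are distinct and of equal length. In a product of code words, the factor $a^{n+3}$ occurs only in the displayed positions. Hence every derivation starting from $\theta(w)$ is the image of a derivation starting from $w$. So $y$ divides $w$ if and only if $\theta(y)$ divides $\theta(w)$, and this is decidable.

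Finally, let $\pres{Mon}{A}{u=v}$ be cancellative, with $|u|\leq|v|$. If $u\equiv v$, then it is free. If $u$ is empty, then it is special, and the result is due to Adian \cite{Adian66}. Otherwise it is cycle-free. Indeed, cancelling a common first or last letter would give a non-trivial equality in which one word is shorter than $u$, and the relation cannot be applied to such a word.
\end{proof}

\subsection{The word problem}

We now prove the corollary stated at the beginning of the article.

\begin{proof}[Proof of the corollary]
Put $x_i\equiv b^ia$ for all $i\geq0$, and write $u\equiv x_mU$ and $v\equiv x_0V$. Let $\Pi=\pres{Mon}{a,b}{u=v}$. Lemma~\ref{Lem:rev} applies to $\Pi$. The monoid
\[
\Pi_0=\pres{Mon}{x_0,\dots,x_m}{x_mU=x_0V}
\]
is cycle-free, so its word and divisibility problems are decidable.

Every word is a product of blocks $x_i$ followed by a power of $b$. An application of the relation exchanges $x_{n+m}U$ and $x_nV$ for some $n\geq0$. This has two consequences in $\Pi$. First, $x_i$ and $x_j$ have no common right multiple unless $m$ divides $i-j$. Second, if $n>m$ and $x_nz$ is equal to a word with a shorter first block, then $U$ divides $z$.

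Call a word \emph{short} if it is a product of $x_0,\dots,x_m$. The word $x_0^{-1}x_m$ reverses to $VU^{-1}$. Suppose that short words $y,z$ have a common right multiple in $\Pi$. By the first consequence, $y^{-1}z$ can be reversed block by block to some $y'(z')^{-1}$, where $y',z'$ are short and $yy'=zz'$ in $\Pi_0$.

Call a word \emph{reduced} if no block $x_n$ with $n>m$ is followed by a suffix which is left divisible by $U$. Let $w\equiv zw_1$ be reduced, where $z$ is its longest short prefix. If a short word $y$ divides $w$, then the word $z'$ above divides $w_1$. Since $w_1$ is a power of $b$ or begins with a long block, the second consequence shows that $z'$ is empty. So $y$ divides $w$ in $\Pi$ if and only if $y$ divides $z$ in $\Pi_0$, and this is decidable. Working from right to left, we can therefore transform any word into a reduced word, by replacing $x_nU$ with $x_{n-m}V$ whenever this is possible and $n>m$.

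If two reduced words are equal in $\Pi$, then their longest short prefixes divide each other in $\Pi_0$, and so are equal there. We cancel them. What remains are either two equal powers of $b$, or two words whose first blocks agree, by the second consequence. We cancel these blocks and repeat. This decides equality in $\Pi$.
\end{proof}

In general, the word problem for one-relation monoids requires left divisibility when $r_a$ and $r_b$ end with the same letter. Lemma~\ref{Lem:rev} remains true in that case. The count in \S\ref{Sec:count}, however, needs a group acting on the divisibility order, and $M$ no longer embeds in one. We leave this case open.

\begin{question}
Are infinite Adian sequences ultimately periodic in every monoid $\pres{Mon}{a,b}{aP=bQ}$?
\end{question}

\end{document}
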